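\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[margin=1.15in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setenumerate{label=(\roman*)}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\bd}{\partial}
\newcommand{\db}{\bar\partial}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\osc}{osc}
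\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Adiabatic gluing for nearby Lagrangians]{Adiabatic gluing for nearby Lagrangians and the Fukaya--Oh correspondence at higher loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Fukaya and Oh identified holomorphic polygons in $T^{*}L$, with boundary on the graphs of $\e\,\d f_{i}$, with gradient trees in $L$. Cant and Chen proved that, in any symplectic manifold and for any topological type, curves with such boundary conditions degenerate to holomorphic curves on $L$ joined by gradient flow lines. We show that constant components of the limit satisfy a period condition, and that every regular configuration satisfying this condition can be glued, uniquely if it is rigid. We then determine, for generic functions, all rigid holomorphic polygons with any number of holes in $T^{*}L$. They correspond to trivalent gradient graphs when there is at most one hole, or when $\dim L$ is $2$ or $3$. With two holes this is false in every dimension at least $4$: the correct correspondence requires vertices which carry a multiply connected conformal structure.
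\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper proves a gluing theorem for holomorphic curves whose boundary lies on several Lagrangians collapsing onto a single one, and uses it to decide how the theorem of Fukaya and Oh \cite{FO} extends from polygons to polygons with holes. Cant and Chen \cite{CC} proved the corresponding compactness theorem, in any symplectic manifold and for domains of any topology. Its converse was known in special cases. These include strips and polygons in cotangent bundles \cite{Fl,FO,Ek} (see also \cite{BZ}), discs with flow lines or trees attached in Legendrian contact homology \cite{EES,EENS}, and flow graphs in three-manifolds and surfaces \cite{ELPS,HTY}. Oh and Zhu \cite{OZ} glue curves joined by a flow segment at immersed points, and outline the application to the pearl complex \cite{BC} of a monotone Lagrangian. The idea that gradient graphs with loops should describe open strings with loops goes back to Fukaya \cite{Fu1,Fu2}.

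Let $L$ be a closed Lagrangian of dimension $d$ in a symplectic manifold $(W,\omega)$. Let $J$ be a tame almost complex structure which is compatible along $L$, and use the metric $g=\omega(-,J-)$ on $L$ to form gradients. Fix a Weinstein neighbourhood whose fibres are tangent to $J(TL)$, and functions $f_{1},\dots,f_{N}$ on $L$ whose differences are Morse. Put
\[
L^{i}_{\e}=\text{graph of }\e\,\d f_{i}.
\]
We study connected $J$-holomorphic curves with boundary on these Lagrangians. They have a puncture, or \emph{corner}, wherever the label $i$ changes.

The limit objects are those of \cite{CC}, in a form convenient for gluing.

\begin{defn}\label{defn:curve}
A \emph{generalized curve} $\Gamma$ is a finite connected graph with the following data.
\begin{enumerate}
\item Each vertex $v$ carries a compact connected Riemann surface $\Sigma_{v}$, with one puncture for each incident half-edge, and a holomorphic map $u_{v}:(\Sigma_{v},\bd\Sigma_{v})\to(W,L)$. Each component of the punctured boundary has a label in $\{1,\dots,N\}$.
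\item Each puncture $p$ has an end $[0,\infty)\times S$, where $S=[0,1]$ or $\R/\Z$. If $p$ is on the boundary, with label $i$ at $t=0$ and $j$ at $t=1$, put $V_{p}=\nabla(f_{j}-f_{i})$, and call $p$ \emph{adiabatic} if $i\ne j$. At interior punctures put $V_{p}=0$. Let $\gamma_{p}$ be the flow line of $V_{p}$ starting at $u_{v}(p)$.
\item An interior edge $e$ joins punctures $p,p'$ which are both interior, or have labels $(i,j)$ and $(j,i)$. It has a length $\ell_{e}\in[0,\infty]$, equal to zero unless it is adiabatic, and $\gamma_{p}(\ell_{e}/2)=\gamma_{p'}(\ell_{e}/2)$. It is \emph{free} if $0<\ell_{e}<\infty$.
\item An exterior edge is adiabatic of infinite length, and $\gamma_{p}(\infty)$ is a prescribed critical point $q_{e}$.
\end{enumerate}
\end{defn}

A flow line with further breakings is put in this form by inserting a constant twice punctured disc on each complete trajectory. Convergence to $\Gamma$ is recalled in \S\ref{sec:plumbing}.

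A constant bordered component other than a disc is always obstructed. For such components the Cauchy--Riemann equation has to be replaced by a finer condition.

\begin{defn}\label{defn:regular}
A vertex $v$ is a \emph{ghost} if $u_{v}$ is a constant $x_{v}$, $\bd\Sigma_{v}\neq\emptyset$, and all incident edges have positive length. Let $Y_{v}:\Sigma_{v}\to T_{x_{v}}L$ be the bounded harmonic function equal to $\nabla f_{i}(x_{v})$ on the boundary components labelled $i$, and put
\[
\per_{v}=[*\d Y_{v}]\in H^{1}(\Sigma_{v};T_{x_{v}}L).
\]
The curve $\Gamma$ is \emph{balanced} if $\per_{v}=0$ at every ghost.

Balanced curves with a given graph are cut out by the Cauchy--Riemann equation at the other vertices, by $\per_{v}=0$ at the ghosts, and by the conditions on the edges. (On an infinite edge, $u_{v}(p)$ must lie on the stable manifold $W^{s}$ of the given critical point.) The unknowns are the complex structures, the maps $u_{v}$ or points $x_{v}$, and the lengths of the free edges. A balanced curve is \emph{regular} if the linearization $\DD_{\Gamma}$ of this system is onto. It is \emph{rigid} if, in addition, all interior edges are free, all constant components are stable, and $\ker\DD_{\Gamma}$ vanishes modulo reparametrization.
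\end{defn}

\begin{theorem}\label{thm:gluing}
The following hold for domains of any genus, with any number of boundary components.
\begin{enumerate}[label=(\alph*)]
\item Every limit of holomorphic curves with boundary on the $L^{i}_{\e_{n}}$, $\e_{n}\to0$, is balanced.
\item Every regular balanced curve is the limit of a sequence of Fredholm regular curves, for every sequence $\e_{n}\to0$. The lengths of the necks belonging to non-free edges can be prescribed.
\item If $\Gamma$ is rigid, there is a family $u_{\Gamma,\e}$, defined for all small $\e$, which converges to $\Gamma$. Every sequence converging to $\Gamma$ is eventually isomorphic to $u_{\Gamma,\e_{n}}$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:bijection}
Let $\M_{\e}$ be the moduli space of curves with a given labelled topological type, given corners, and homotopy class in a given set. Let $\M_{0}$ be the set of rigid generalized curves with these data. Suppose that every sequence $u_{n}\in\M_{\e_{n}}$, $\e_{n}\to0$, has a subsequence converging to an element of $\M_{0}$. Then $\M_{0}$ is finite, and $\Gamma\mapsto u_{\Gamma,\e}$ is a bijection $\M_{0}\to\M_{\e}$ for all small $\e$.
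\end{cor}

Now let $W=T^{*}L$. A \emph{polygon of type $(k,b)$} is a disc with $k$ corners from which $b$ holes have been removed. Its $k$ sides and $b$ holes carry distinct labels. The moduli space $\RR_{k,b}$ of these surfaces has dimension $k+3b-3$. Take $N=k+b$, fix critical points $q_{1},\dots,q_{k}$ for the corners, and let $\M_{\e}$ be the space of all holomorphic polygons of type $(k,b)$ with these corners. Its virtual dimension is
\begin{equation}\label{eq:vdim}
d(1-b)+k+3b-3-\textstyle\sum_{i}\codim W^{s}(q_{i}).
\end{equation}
A \emph{gradient graph} is a balanced generalized curve whose vertices are stable ghosts and whose interior edges are non-constant flow lines of finite length. It is \emph{trivalent} if all vertices are triangles, in which case balancing is automatic. Trivalent gradient graphs are the direct generalization of the trees of \cite{FO}: they are planar graphs with $k$ legs and $b$ loops.

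\begin{theorem}\label{thm:planar}
Let $d\ge2$, $k\ge2$ and $(k,b)\ne(2,0)$, and let $f_{1},\dots,f_{k+b}$ be generic. Suppose that \eqref{eq:vdim} vanishes. Then there are finitely many gradient graphs of type $(k,b)$ with the given corners, all of them are rigid, and they are in bijection with $\M_{\e}$ for all small $\e$.

Each vertex of such a graph is either a triangle, or a polygon of type $(k_{v},b_{v})$ with
\begin{equation}\label{eq:exceptional}
k_{v}\ge5,\qquad b_{v}\ge2,\qquad (d-3)b_{v}\ge k_{v}-3.
\end{equation}
In particular, if $b\le1$ or $d\le3$, then $\M_{\e}$ is in bijection with the trivalent gradient graphs.
\end{theorem}

Both thresholds are sharp.

\begin{theorem}\label{thm:failure}
Let $(L,g)$ be any closed Riemannian manifold of dimension $d\ge4$, and let $(k,b)=(d+1,2)$. For generic $(f_{i})$ in a non-empty open set, there are corners for which \eqref{eq:vdim} vanishes and, for all small $\e$, the space $\M_{\e}$ has more elements than there are trivalent gradient graphs. If $d=4$, the open set can be chosen so that the difference is odd.
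\end{theorem}

Thus, in dimension four, trivalent graphs do not even give the correct count modulo two.

\begin{remark}
We treat a single limiting Lagrangian, and do not discuss orientations. For general $W$, regularity is a hypothesis, since multiply covered discs and spheres may violate it. In positive genus, Theorem \ref{thm:gluing} applies to $T^{*}L$, but we do not obtain a complete classification as in Theorem \ref{thm:planar}.
\end{remark}

\subsubsection*{Outline of paper}
A neck which follows a flow line has length of order $1/\e$ and derivative of order $\e$. We therefore measure sections by \emph{summing} their norms over unit squares. In these $\ell^{1}$ norms the non-linear estimates are uniform in $\e$, and uniqueness holds in a $C^{0}$ neighbourhood of the approximate solution. This is exactly the closeness supplied by \cite{CC}. We fix coordinates in \S\ref{sec:coordinates}, prove the model estimates in \S\ref{sec:apriori}, and glue in \S\ref{sec:gluing}.

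In \S\ref{sec:harmonic} we study the period condition on polygons with holes. Theorems \ref{thm:planar} and \ref{thm:failure} are proved in \S\ref{sec:cotangent}. The main point there is that the period condition survives when the conformal structure of a vertex degenerates, at any rate relative to $\e$.

\subsection{Fukaya and Oh's 1997 paper}
Near a vertex $x$ of a gradient tree, Fukaya and Oh model the holomorphic disc on $x+\e\zeta$, where $\zeta$ is a holomorphic map to $\C^{d}$ with boundary on the affine spaces $\R^{d}+\ii\nabla f_{i}(x)$. We use the same model. The imaginary part of $\zeta$ must be $Y_{v}$, so $\zeta$ exists precisely when $\per_{v}=0$. Conditions of a similar nature on contracted components are familiar from tropical geometry \cite{Sp} and from the study of ghost bubbles \cite{ES}.

On a disc the condition is empty. The conformal structure of a vertex can then be varied freely, and this is why rigid trees are trivalent. On a polygon with holes, the condition says that the covector $\d f_{\alpha}(x)$ of each hole is an average of the covectors of the sides. The weights are harmonic measures, and they form a map
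\[
c:\RR_{k,b}\to(\Delta^{k-1})^{b}
\]
to a product of simplices. A vertex can be rigid only where $c$ is an immersion. This requires $k+3b-3\le b(k-1)$, that is, $(k-4)(b-1)\ge1$. After the triangle, the first candidate is the pentagon with two holes, and we show that it does occur.

\section{Coordinates and plumbed domains}\label{sec:coordinates}

\subsection{Standard charts}
Let $Q$ be local coordinates on $L$, and let $P^{\sharp}$ be the vector dual to a covector $P$. We call $z=Q+\ii P^{\sharp}$ a \emph{standard chart}. In it, $L=\R^{d}$ and $J=\ii$ along $L$. Translation by $\d f_{i}$ is the map $z\mapsto z+\ii\nabla f_{i}(\re z)$.

\subsection{Plumbing and convergence}\label{sec:plumbing}
Given $\Gamma$, add marked points so that every $\Sigma_{v}$ is stable. Parametrize its deformations by complex structures $\jj_{\lambda}$ which are fixed on the ends and near the marked points. The complement of the ends is the \emph{thick part}. Given numbers $T=(T_{e})$, join the two ends of each interior edge into a neck $[0,T_{e}]\times S$, with a twist if $S=\R/\Z$. Call the result $\Sigma(\lambda,T)$; twists are suppressed from the notation. It carries a metric which is flat on the necks and fixed on the thick parts. Put $T_{e}=\infty$ for exterior edges.

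Curves $u_{n}$ with boundary on the $L^{i}_{\e_{n}}$ \emph{converge} to $\Gamma$ if their domains can be identified with $\Sigma(\lambda_{n},T_{n})$ in such a way that:
\begin{enumerate}
\item $\lambda_{n}\to0$, $T_{e,n}\to\infty$, and $\e_{n}T_{e,n}\to\ell_{e}$ for adiabatic $e$;
\item $u_{n}\to u_{v}$ uniformly on compact subsets of the punctured surface $\Sigma_{v}$;
\item on the half-neck belonging to each puncture $p$,
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\sup_{R\le s\le T_{e,n}/2}\mathrm{dist}\big(u_{n}(s,t),\gamma_{p}(\e_{n}s)\big)=0.
\]
\end{enumerate}

\begin{theorem}[Cant--Chen \cite{CC}]\label{thm:CC}
A sequence of holomorphic curves with boundary on the $L^{i}_{\e_{n}}$, $\e_{n}\to0$, with bounded energy and topology and with images in a compact set, has a convergent subsequence.
\end{theorem}

In \cite{CC}, convergence is phrased by cutting the domains into pieces. The form above follows because, after doubling, $(\lambda,T)$ are local coordinates on the Deligne--Mumford space; see \cite{Liu}. The two descriptions of a neck differ by a bounded change of coordinates, which does not affect (iii).

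\subsection{Straightening the boundary condition}
Let $X_{i}$ be a compactly supported vector field on $W$ which generates translation by $\d f_{i}$ near $L$. For $a\in\R^{N}$, let $\Phi_{a}$ be the time one flow of $\sum a_{i}X_{i}$. Put $J_{a}=\Phi_{a}^{*}J$ and $X_{i,a}=(\d\Phi_{a})^{-1}\bd\Phi_{a}/\bd a_{i}$. Near $L$, and for small $a$, we have $X_{i,a}=X_{i}$.

Choose smooth maps $y:\Sigma_{v}\to\R^{N}$ equal to the basis vector $e_{i}$ on the boundary labelled $i$, to $(1-t)e_{i}+te_{j}$ on strip-like ends, and to $0$ on cylindrical ends and near interior marked points. Write $u(z)=\Phi_{\e y(z)}(\tilde u(z))$. Then $u$ is holomorphic with boundary on the $L^{i}_{\e}$ if and only if $\tilde u$ has boundary on $L$ and
\begin{equation}\label{eq:straight}
\big(\d\tilde u+\e\textstyle\sum_{i}\d y_{i}\otimes X_{i,\e y}(\tilde u)\big)^{0,1}=0
\end{equation}
with respect to $\jj_{\lambda}$ and $J_{\e y}=J+O(\e)$. On a strip mapped near $L$ this reads
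\begin{equation}\label{eq:strip}
\bd_{s}\tilde u+J_{\e y}(\tilde u)\big(\bd_{t}\tilde u+\e(X_{j}-X_{i})(\tilde u)\big)=0,
\end{equation}
as in \cite{Fl}. Along $L$ we have $J(X_{j}-X_{i})=-V_{p}$.

\section{A priori estimates in $\ell^{1}$ norms}\label{sec:apriori}

Divide each domain into \emph{cells}: the thick parts, and pieces of necks and ends of length between $1$ and $2$. For a positive weight $m$, put
\[
\norm{\eta}_{m}=\sum_{\text{cells }Z}(\sup_{Z}m)\norm{\eta}_{L^{4}(Z)}.
\]
Thus $\norm{-}_{1}$ refers to the weight $m=1$. We extend $s$ by zero over the thick parts. Constants $C$ never depend on the lengths of necks.

\subsection{Estimates on necks}
For a map $\xi$ from a neck to $\C^{d}$ with real boundary values, let $\bar\xi(s)$ be the mean over $t$ of $\re\xi$ on a strip, and of $\xi$ on a cylinder. Put $\xi^{\perp}=\xi-\bar\xi$.

\begin{lemma}\label{lemma:neck}
Let $\xi$ be defined on $[r_{0}-1,r_{1}+1]\times S$, and let $o_{0},o_{1}$ be its oscillations on the two extreme slices. For $m=1$ or $m=e^{-s}$,
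\begin{align*}
\norm{\d\xi}_{m}&\le C\big(\norm{\db\xi}_{m}+m(r_{0})o_{0}+m(r_{1})o_{1}\big),\\
\sup\abs{\xi^{\perp}}&\le C\big(\textstyle\sup_{Z}\norm{\db\xi}_{L^{4}(Z)}+o_{0}+o_{1}\big),
\end{align*}
where the left sides are taken over $[r_{0},r_{1}]\times S$.
\end{lemma}
\begin{proof}
Double a strip to a cylinder by reflection, and put $\eta=\bd_{s}\xi+\ii\bd_{t}\xi$. Then $\bar\xi'$ is the mean of $\eta$. On functions of mean zero, the spectrum of $\ii\bd_{t}$ avoids $(-\pi,\pi)$. Integrating each Fourier mode in its decaying direction gives, for the $L^{2}$ norms on slices,
\[
\norm{\xi^{\perp}(s)}\le C\Big(\int e^{-\pi\abs{s-s'}}\norm{\eta(s')}\d s'+e^{-\pi(s-r_{0})}o_{0}+e^{-\pi(r_{1}-s)}o_{1}\Big).
\]
The local elliptic estimate bounds the $W^{1,4}$ norm of $\xi^{\perp}$ on a cell by the $L^{4}$ norm of $\eta$ and the $L^{2}$ norm of $\xi^{\perp}$ on a slightly larger set. The second inequality follows. For the first, multiply by $m$ and sum over the cells, using $m(s)\le e^{\abs{s-s'}}m(s')$ and $1<\pi$.
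\end{proof}

\begin{lemma}\label{lemma:ode}
Let $M_{0}$ be a matrix without imaginary eigenvalues, and let $M(\tau)$ be uniformly close enough to $M_{0}$. A bounded solution of $\xi'-M\xi=\rho$ on an interval or half-line satisfies
\[
\sup\abs{\xi}+\int\abs{\xi}\le C\Big(\int\abs{\rho}+\sum_{\text{finite endpoints}}\abs{\xi}\Big).
\]
\end{lemma}
\begin{proof}
For $M=M_{0}$, integrate the stable component forwards and the unstable component backwards. The kernel decays exponentially, so the general case follows by a Neumann series, which converges in both $L^{1}$ and $L^{\infty}$.
\end{proof}

\subsection{Estimates on ghosts}
Let $\Sigma$ be a connected bordered surface whose ends are all strip-like, and put $\Sigma^{r}=\{s\le r\}$.

\begin{lemma}\label{lemma:ghost}
For $r\ge1$, every $\xi:\Sigma^{r+1}\to\C^{d}$ with real boundary values satisfies
\[
\norm{\d\xi}_{e^{-s},\Sigma^{r}}\le C\big(\norm{\db\xi}_{e^{-s},\Sigma^{r+1}}+e^{-r}\sup\abs{\xi}\big).
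\]
\end{lemma}
\begin{proof}
Lemma \ref{lemma:neck} and the local elliptic estimate give this inequality with an additional term $\osc_{\Sigma^{2}}\xi$ on the right. If that term cannot be dropped, there are $\xi_{n}$ and $r_{n}$ for which it equals $1$ while the other two terms tend to zero. Then $r_{n}\to\infty$. After subtracting real constants, a subsequence converges on compact sets to a non-constant holomorphic map with real boundary values and growth $O(e^{s})$. Since $1<\pi$, its singularities at the punctures are removable. Its imaginary part then vanishes by the maximum principle, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}(a)]
Let $v$ be a ghost and $r=\e_{n}^{-1/2}$. The incident edges have positive length, so $\Sigma_{v}^{r+2}$ lies in the domain of $u_{n}$, and $\tilde u_{n}\to x_{v}$ uniformly on it. In particular $\d\tilde u_{n}$ is bounded on $\Sigma^{r+1}_{v}$. In a standard chart, \eqref{eq:straight} gives $\abs{\db\tilde u_{n}}\le o(1)\abs{\d\tilde u_{n}}+C\e_{n}$. Lemma \ref{lemma:ghost} yields
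\[
\norm{\d\tilde u_{n}}_{e^{-s},\Sigma_{v}^{r}}\le C(\e_{n}+e^{-r})\le C\e_{n}.
\]
Hence, after real translations, a subsequence of $u_{n}/\e_{n}$ converges to a holomorphic map $\zeta$ of growth $O(e^{s})$, with $\im\zeta=\nabla f_{i}(x_{v})$ on the boundary labelled $i$. On each end, $\zeta$ differs from an affine function of $s+\ii t$ by a map with real boundary values, whose singularity is removable. So $\im\zeta$ is bounded and equals $Y_{v}$. Therefore $*\d Y_{v}=-\d\re\zeta$ is exact.
\end{proof}

\section{Adiabatic gluing}\label{sec:gluing}

Throughout this section, $\Gamma$ is balanced and regular, and $\e=\e_{n}\to0$. For non-free edges, fix any twists and any lengths $T_{e}=T_{e,n}$ allowed by \S\ref{sec:plumbing}(i). For a free edge, put $T_{e}=\ell_{e}/\e$, and choose a function $\chi$ of integral one supported in $(\ell_{e}/4,3\ell_{e}/4)$. We vary the length of this neck to $(\ell_{e}+\lambda_{e})/\e$ by multiplying $J_{\e y}$ in \eqref{eq:strip} by $1+\lambda_{e}\chi(\e s)$. From now on, $\lambda$ includes the parameters $\lambda_{e}$.

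\subsection{The approximate solution}
Choose an auxiliary metric on $W$ for which $L$ is totally geodesic and which is Euclidean in a standard chart around each ghost point. At a ghost, let $\zeta_{v}$ be a holomorphic map with imaginary part $Y_{v}$. Put $R_{p}=\min(\e^{-1/2},T_{e}/4)$. On the part of $\Sigma_{v}$ where $s\le R_{p}$, define
\[
w_{n}=\begin{cases}x_{v}+\e\big(\zeta_{v}-\ii\sum_{i}y_{i}\nabla f_{i}(x_{v})\big)&\text{if $v$ is a ghost},\\ u_{v}&\text{otherwise}.\end{cases}
\]
For $R_{p}+1\le s\le T_{e}/2-1$ put $w_{n}=\gamma_{p}(\e s)$. The remaining gaps have bounded length, and the values on their two sides differ by $o(1)$. Fill them by interpolation, keeping the boundary on $L$.

Let $m=1+\e^{-1}e^{-s}$ on the parts $s\le R_{p}$ of the ghosts, and $m=1$ elsewhere. Let $\hat\e$ equal $\e$ on the thick parts and on adiabatic necks and ends, and $0$ elsewhere. For sections $\xi$ of $w_{n}^{*}TW$ which are tangent to $L$ on the boundary, define
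\[
\norm{\xi}=\sup\abs{\xi}+\norm{\nabla\xi}_{m}+\norm{\hat\e\,\xi}_{1}.
\]
Let $F_{n}(\lambda,\xi)$ be the left side of \eqref{eq:straight} for $\tilde u=\exp_{w_{n}}\xi$, transported back to a $(0,1)$-form along $w_{n}$. We measure it with $\norm{-}_{m}$.

\begin{lemma}\label{lemma:nonlinear}
We have $\norm{F_{n}(0)}_{m}\to0$. If $\abs{\lambda}+\sup\abs{\xi}$ is small, then
\begin{align}
\norm{\d F_{n}(\lambda,\xi)-\d F_{n}(0)}&\le C(\abs{\lambda}+\norm{\xi}),\label{eq:lipschitz}\\
\norm{F_{n}(\lambda,\xi)-F_{n}(0)-\d F_{n}(0)(\lambda,\xi)}_{m}&\le C(\abs{\lambda}+\sup\abs{\xi})(\abs{\lambda}+\norm{\xi}).\label{eq:remainder}
\end{align}
\end{lemma}
\begin{proof}
Where $w_{n}=u_{v}$, the error is pointwise $O(\e)$, and contributes $O(\e^{1/2})$. On a ghost, the form in \eqref{eq:straight} is $\e\,\d\zeta_{v}+O(\e^{2}(1+s))$, and $J_{\e y}(w_{n})=\ii+O(\e)$. So the error is $O(\e^{2}(1+s))$, and contributes $O(\e)$ in spite of the weight. Where $w_{n}=\gamma_{p}(\e s)$, the error is $O(\e^{2}\abs{V_{p}(w_{n})})$. This contributes $O(\e)$, because gradient lines have finite arc length. Each gap contributes $o(1)$.

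The map $F_{n}$ has the pointwise form
\[
F_{n}(\lambda,\xi)=A(\lambda,\xi)\nabla\xi+B(\lambda,\xi)\,\d w_{n}+\hat\e\,E(\lambda,\xi),
\]
where the derivatives of $A,B,E$ in $(\lambda,\xi)$ are uniformly bounded. Now $\norm{\d w_{n}}_{m}\le C$ and $\norm{\hat\e\,\xi}_{m}\le C\norm{\xi}$. Moreover, $F_{n}$ depends on $\lambda$ only over the thick parts and the free necks, and there $\norm{\hat\e}_{m}\le C$. Both inequalities follow from Taylor's formula.
\end{proof}

The same observations show that $\bd_{\lambda}F_{n}(0)$ is uniformly bounded.

\subsection{The linearized operator}
Let $D_{n}=\bd_{\xi}F_{n}(0)$. We write $\delta$ for any quantity with $\lim_{R\to\infty}\limsup_{n\to\infty}\delta=0$.

Consider the region $[R,T_{e}-R]\times S$ of a neck or end. On it, $\abs{\d w_{n}}\le\delta$. For a strip, trivialize $w_{n}^{*}TW$ by complexifying a parallel frame of $TL$ along the flow line, and extend this frame over the two outer portions by standard charts. For a cylinder, use one chart with $J=\ii$ at the origin. Then, up to a constant factor,
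\begin{equation}\label{eq:fast}
D_{n}\xi=\bd_{s}\xi+\ii\bd_{t}\xi+O(\delta)\abs{\nabla\xi}+O(\abs{\d w_{n}}+\hat\e)\abs{\xi}.
\end{equation}
The mean value satisfies the linearized flow equation approximately:
\begin{equation}\label{eq:slow}
\int_{R}^{T_{e}-R}\abs{\bar\xi'-\e\nabla_{\bar\xi}V_{p}-\e\lambda_{e}\chi(\e s)V_{p}}\d s\le C\norm{\d F_{n}(0)(\lambda,\xi)}_{1}+\delta(\abs{\lambda}+\norm{\xi}).
\end{equation}
Here $\lambda_{e}=0$ for non-free edges. To prove this, take the mean of the linearized equation. The first order error in \eqref{eq:fast} contributes $\delta\norm{\xi}$. Over the gaps and the portions $R\le s\le R_{p}$, the integral of $\abs{\d w_{n}}+\hat\e$ is at most $\delta$. On the rest, \eqref{eq:strip} shows that the zeroth order coefficient is $O(\hat\e)$, and that it equals $-\e\nabla V_{p}+O(\hat\e^{2})$ on real vectors. The resulting error is at most $C\e(\norm{\xi^{\perp}}_{1}+\norm{\hat\e\,\xi}_{1})$, which is $O(\e)\norm{\xi}$ by the Poincar\'e inequality in $t$. Finally, the derivative in $\lambda_{e}$ is $\chi(\e s)(-\e V_{p}+O(\e^{2}))$.

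\begin{lemma}\label{lemma:semi}
For large $n$ we have $\norm{\xi}\le C(\norm{D_{n}\xi}_{m}+\sup\abs{\xi})$.
\end{lemma}
\begin{proof}
Put $\Theta=\norm{D_{n}\xi}_{m}+\sup\abs{\xi}$. On an adiabatic neck or end, use the slow time $\tau=\e s$. Bounded intervals of $\tau$ contribute at most $C\sup\abs{\xi}$ to $\norm{\hat\e\,\xi}_{1}$. Outside such intervals the flow line is close to one critical point, so Lemma \ref{lemma:ode} and \eqref{eq:slow} apply. Together with the Poincar\'e inequality, this gives
\[
\norm{\hat\e\,\xi}_{1}\le C\Theta+\delta\norm{\xi}.
\]
Lemma \ref{lemma:neck} and \eqref{eq:fast} now give the same bound for $\norm{\nabla\xi}_{1}$ over the regions $[R+1,T_{e}-R-1]\times S$. The rest of the domain has bounded size, and there the local elliptic estimate gives a bound $C_{R}\Theta$.

On the part $s\le R_{p}$ of a ghost, $D_{n}\xi=\db\xi+o(1)\abs{\d\xi}+O(\e)\abs{\xi}$. Apply Lemma \ref{lemma:ghost} with $r=\e^{-1/2}-1$ and divide by $\e$. Since $e^{-r}/\e\to0$, we obtain $\e^{-1}\norm{\d\xi}_{e^{-s}}\le C\Theta+o(1)\norm{\xi}$. Add these estimates, and fix $R$ so large that the multiples of $\norm{\xi}$ can be absorbed.
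\end{proof}

An element of $\ker\DD_{\Gamma}$ is determined by $\lambda$ and by its values at finitely many points of the $\Sigma_{v}$. Choose a linear function $K$ of these data which maps $\ker\DD_{\Gamma}$ isomorphically onto a Euclidean space. At ghosts we use the real part of the value, so that $K(\lambda,\xi)$ also makes sense along $w_{n}$.

\begin{prop}\label{prop:invertible}
For large $n$, the operator $(\d F_{n}(0),K)$ is invertible, and its inverse is uniformly bounded.
\end{prop}
\begin{proof}
We first prove a uniform lower bound. Suppose that $\abs{\lambda_{n}}+\norm{\xi_{n}}=1$ and that the images tend to zero. Pass to a subsequence with $\lambda_{n}\to\lambda$.

At a vertex which is not a ghost, $\xi_{n}$ converges on compact sets to a bounded solution $\xi_{v}$ of the linearized Cauchy--Riemann equation with parameter $\lambda$. It extends over the punctures.

At a ghost, the weight forces $\xi_{n}$ to converge to a constant $\xi_{v}\in\R^{d}$. For a boundary point $z_{0}$, it also forces a subsequence of $(\xi_{n}-\xi_{n}(z_{0}))/\e$ to converge to some $\eta$ with real boundary values and growth $O(e^{s})$. Let $\dot a_{i}$ be the derivative of $\nabla f_{i}$ at $x_{v}$ in the direction $\xi_{v}$, and put $\dot\zeta=\eta+\ii\sum y_{i}\dot a_{i}$. Divide the linearized equation by $\e$. Terms containing the derivative of $J$ disappear in the limit, since $J$ is constant along $\R^{d}$. What remains is
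\[
\db\dot\zeta+\tfrac12\ii\,\d\zeta_{v}\circ\dot\jj(\lambda)=0,\qquad\im\dot\zeta=\dot a_{i}\text{ on the boundary labelled }i.
\]
As in the proof of Theorem \ref{thm:gluing}(a), $\im\dot\zeta$ is bounded. The equation is the linearization of $*\d\im\zeta=-\d\re\zeta$. So $\im\dot\zeta$ is the first variation of $Y_{v}$, and the first variation of $*\d Y_{v}$ is exact. In other words, $\d\per_{v}(\lambda,\xi_{v})=0$.

On a neck, \eqref{eq:slow} and Gronwall's inequality show that, over bounded intervals of $\tau$, the mean $\bar\xi_{n}$ is within $\delta$ of the solution of the linearized flow equation starting at $\xi_{v}(p)$. If $\ell_{e}<\infty$ and $\varphi$ is the flow of $V_{p}$, it follows that
\[
\xi_{v'}(p')=\d\varphi^{\ell_{e}}\xi_{v}(p)+\lambda_{e}V_{p}.
\]
If $\ell_{e}=\infty$, that solution is bounded, so $\xi_{v}(p)$ is tangent to the stable manifold.

Thus $(\lambda,(\xi_{v}))$ lies in $\ker\DD_{\Gamma}\cap\ker K$, and vanishes. Consequently $\abs{\bar\xi_{n}}\le\delta$ over bounded intervals of $\tau$. By Lemma \ref{lemma:ode}, $\bar\xi_{n}$ is then also small over the remaining intervals, which lie near critical points. By \eqref{eq:fast} and the second estimate in Lemma \ref{lemma:neck}, $\abs{\xi_{n}^{\perp}}\le\delta$. Hence $\sup\abs{\xi_{n}}\to0$. Lemma \ref{lemma:semi} gives $\norm{\xi_{n}}\to0$, a contradiction.

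It remains to see that the index is zero. For fixed $n$ the corners are transverse intersections. The model operators on the ends therefore have exponentially decaying Green's functions, and $D_{n}$ is Fredholm in our norms with its usual index,
\[
d\,\chi(\Sigma)+\textstyle\sum_{v}\mu(u_{v})-\sum_{e\text{ exterior}}\codim W^{s}(q_{e}).
\]
Here $\chi(\Sigma)$ is the Euler characteristic of the compact plumbed surface and $\mu$ is the Maslov index. This is the Riemann--Roch formula, corrected by the $d$ small eigenvalues at each corner, which to first order are $\e$ times those of the Hessian. In the index of $\DD_{\Gamma}$ with $\lambda$ fixed, a vertex contributes $d\,\chi(\Sigma_{v})+\mu(u_{v})$; for a ghost this number is $d-d\,b_{1}(\Sigma_{v})$, as it should be. An interior edge imposes $d$ conditions if it is a strip and $2d$ if it is a cylinder, and lowers the Euler characteristic by $1$ or $2$ accordingly. So $\d F_{n}(0)$ and $\DD_{\Gamma}$ have the same index, namely $\dim\ker\DD_{\Gamma}$.
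\end{proof}

\subsection{Conclusion of the gluing argument}

\begin{proof}[Proof of Theorem \ref{thm:gluing}(b) and (c)]
By Proposition \ref{prop:invertible}, \eqref{eq:lipschitz} and the contraction mapping principle, $(F_{n},K)$ has exactly one zero in a ball of fixed radius, for all large $n$. This zero has norm $O(\norm{F_{n}(0)}_{m})$, and the linearization there is invertible. This proves (b).

In fact the zero is unique in a $C^{0}$ neighbourhood. Every solution converges exponentially at its corners \cite{RS}, so $\norm{\xi}$ is finite. Proposition \ref{prop:invertible} and \eqref{eq:remainder} then give
\[
\abs{\lambda}+\norm{\xi}\le C\norm{F_{n}(0)}_{m}+C(\abs{\lambda}+\sup\abs{\xi})(\abs{\lambda}+\norm{\xi}).
\]
If $\abs{\lambda}+\sup\abs{\xi}$ is small, the last term is absorbed, and $(\lambda,\xi)$ lies in the ball.

Now let $\Gamma$ be rigid. No neck lengths have to be chosen, and the sequence $\e_{n}$ was arbitrary, so the construction defines $u_{\Gamma,\e}$ for all small $\e$. Marked points are needed only on non-constant components. Take them to be interior points at which $u_{v}$ is immersed. The kernel of $\DD_{\Gamma}$ consists of the motions of these points, so we may let $K$ record the components of $\xi$ tangent to $u_{v}$ there. Then $K=0$ says that the marked points are mapped to slices of codimension two transverse to $u_{v}$.

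Given any sequence converging to $\Gamma$, place the marked points at its intersections with these slices, and put $\lambda_{e}=\e_{n}T_{e,n}-\ell_{e}$. By \S\ref{sec:plumbing}, we obtain zeros of $(F_{n},K)$ with $\abs{\lambda}+\sup\abs{\xi}\to0$. They eventually agree with the zeros constructed above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bijection}]
Rigid curves are isolated, so we may list the elements of $\M_{0}$ as $\Gamma_{1},\Gamma_{2},\dots$. A sequence has at most one rigid limit, because its stable nodal limit and the limits of $\e_{n}T_{e,n}$ are unique. Hence any finite number of the $u_{\Gamma_{j},\e}$ are distinct for small $\e$.

If the list is infinite, choose $\e_{n}\to0$ so that $u_{\Gamma_{1},\e_{n}},\dots,u_{\Gamma_{n},\e_{n}}$ are defined and distinct. A subsequence of $u_{\Gamma_{n},\e_{n}}$ converges to some $\Gamma_{j}$, contradicting Theorem \ref{thm:gluing}(c). So $\M_{0}$ is finite, and the map is injective for small $\e$. A sequence of curves outside its image, with $\e_{n}\to0$, would contradict (c) in the same way.
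\end{proof}

\section{Harmonic measure on polygons with holes}\label{sec:harmonic}

Let $\Sigma\in\RR_{k,b}$. We index its sides by $i$ and its holes by $\alpha,\beta$. Let $h_{\alpha}$ be the harmonic function which vanishes on the outer circle, is constant on each hole, and for which $\theta_{\alpha}=*\d h_{\alpha}$ has integral $\delta_{\alpha\beta}$ over the hole $\beta$. Put
\[
c_{\alpha i}(\Sigma)=-\int_{\text{side }i}\theta_{\alpha}.
\]
These numbers are positive and $\sum_{i}c_{\alpha i}=1$. They define the map $c:\RR_{k,b}\to(\Delta^{k-1})^{b}$.

If $Y$ is bounded and harmonic, with constant boundary values $a_{i}$ and $a_{\alpha}$, then Green's formula gives
\[
a_{\alpha}-\sum_{i}c_{\alpha i}a_{i}=\sum_{\beta}h_{\alpha}|_{\beta}\oint_{\beta}*\d Y.
\]
The matrix $(h_{\alpha}|_{\beta})$ is the Gram matrix of the $\d h_{\alpha}$, so it is invertible. For a ghost $\Sigma$ at $x$, the equation $\per=0$ is therefore equivalent, together with its linearization, to
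\begin{equation}\label{eq:balance}
\d f_{\alpha}(x)=\sum_{i}c_{\alpha i}\,\d f_{i}(x)\qquad\text{for every hole }\alpha.
\end{equation}

\subsection{Uniform bounds}

\begin{lemma}\label{lemma:theta}
Consider a sequence of discs with $b$ holes, with or without corners, obtained by plumbing a fixed nodal surface with $\lambda_{n}\to0$ and $T_{n}\to\infty$. Then $\int_{\bd\Sigma}\abs{\theta_{\alpha}}$ and $\sup\abs{\theta_{\alpha}}$ are bounded, and so is the area integral of $\abs{\theta_{\alpha}}$ over each strip-like neck or end.
\end{lemma}
\begin{proof}
Drop the index $\alpha$, and let $\beta,\beta'$ range over all boundary circles. Let $\varpi_{\beta}$ be the harmonic function equal to $1$ on $\beta$ and to $0$ on the other circles. Since $\sum\varpi_{\beta}=1$, we have
\[
\theta=\sum_{\beta'\ne\beta}(h|_{\beta'}-h|_{\beta})*\d\varpi_{\beta'}.
\]
On $\beta$, each form $-*\d\varpi_{\beta'}$ is positive, and its mass $C_{\beta\beta'}$ is symmetric in $\beta,\beta'$. The numbers $C_{\beta\beta'}(h|_{\beta}-h|_{\beta'})$ form a unit flow from $\alpha$ to the outer circle in a finite network. This flow has a potential, so it has no cycles, and each of its currents is at most $1$. Hence $\int_{\bd\Sigma}\abs{\theta}\le b(b+1)$.

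Suppose that the holomorphic forms $\sigma=\d h+\ii\theta$ are unbounded. Divide them by their suprema and recentre. We obtain a non-zero bounded holomorphic form on a component of the nodal surface, an infinite strip, or an infinite cylinder. If this surface has boundary, the form vanishes along it by the first bound, which is impossible. Otherwise it is a punctured sphere, and the form has at most simple poles. Every simple loop in a planar surface encloses a set of holes, so the period of $\sigma$ along it is $0$ or $\pm\ii$. The residues of the limit therefore vanish, which is again impossible.

On a strip of length $T$, the bounded form $\sigma$ is imaginary along the boundary. It is therefore a constant form plus $O(e^{-\pi s}+e^{-\pi(T-s)})$. The last assertion now follows from the first.
\end{proof}

\subsection{The limit set}
Let $\Lambda_{k,b}$ be the set of limits of $c(\Sigma_{n})$, where $\Sigma_{n}$ leaves every compact subset of $\RR_{k,b}$.

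\begin{lemma}\label{lemma:limitset}
The set $\Lambda_{k,b}$ is contained in a countable union of smooth manifolds of dimension less than $\dim\RR_{k,b}$.
\end{lemma}
\begin{proof}
The double of $\Sigma$ is a real curve of genus $b$ with $k$ marked points. Cover the nodal real curves by countably many compact boxes in plumbing charts. Over each box, choose a holomorphic frame for the bundle of holomorphic differentials.

Near a node $zz'=\tau$, a member of the frame is $\phi\,\d z/z$, with $\phi$ holomorphic in $z,z'$ and the other parameters. Integrating its power series shows that its integral over a side or a hole has the form $A+\sum_{e}A_{e}\log\abs{\tau_{e}}$, with $A$ and $A_{e}$ analytic near the box. The entries of $c$ are rational functions of these integrals.

Thus the graph of $c$ over the box is definable in the structure $\R_{\mathrm{an},\exp}$. This structure is o-minimal, and its definable sets are finite unions of analytic manifolds \cite{DM}. For a non-empty definable set $G$, one has $\dim(\overline G\setminus G)<\dim G$ \cite[Chapter 4]{vdD}. Apply this to the graph, and project to the target of $c$.
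\end{proof}

\subsection{Pentagons with two holes}
Both $\RR_{5,2}$ and $(\Delta^{4})^{2}$ have dimension eight.

\begin{prop}\label{prop:odd}
Over some non-empty open set, $c:\RR_{5,2}\to(\Delta^{4})^{2}$ is a covering with an odd number of sheets. For every $k\ge5$, the map $c$ is an immersion at some point of $\RR_{k,2}$.
\end{prop}
\begin{proof}
The idea is that the degree of $c$ jumps when a hole shrinks to a point. Represent each surface as a round disc with two round holes, and allow the radii to vanish. This gives a manifold with corners $\RR^{+}\supset\RR_{5,2}$, whose boundary has two faces. The map $c$ extends continuously: if the hole $\alpha$ is a point, then $h_{\alpha}$ has a logarithmic pole there. Regard $c$ as a $2\times5$ matrix, and let $U$ be the set of matrices all of whose $2\times2$ minors are non-zero.

\emph{Step 1: $c:\RR^{+}\to(\Delta^{4})^{2}$ is proper over $U$.} It suffices to consider a sequence in $\RR_{5,2}$ which leaves every compact subset of $\RR^{+}$. Forget the corners. If the resulting pairs of pants converge, possibly with holes shrinking to points, then two corners collide and a column of $c$ tends to zero. If the outer circle collapses, then $\theta_{1}$ and $\theta_{2}$ both approach the uniform measure on it, and all minors tend to zero.

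Otherwise, an essential arc is pinched. By Lemma \ref{lemma:theta}, the forms $\sigma_{\alpha}=\d h_{\alpha}+\ii\theta_{\alpha}$ converge to sections of the dualizing sheaf of a stable curve of genus two. Their residues at pinched arcs vanish, since their mass on the boundary is bounded. We claim that the outer circle is a union of two intervals, on each of which the vector valued measure $(\theta_{1},\theta_{2})$ has constant direction, up to an error of mass $o(1)$.

A long strip joining the outer circle to a hole carries a measure of constant direction, given by the constant Fourier modes. There is at most one such strip for each hole. A long strip with both sides on the outer circle has no constant mode. If there are two strips of the first kind, the limit forms vanish, and the claim follows. If there is one, the limit forms are proportional, and we take that strip and its complement. If there is none, then either the arc between the holes is pinched, and the limit forms are again proportional, or a separating arc is pinched. In the last case the double splits into two curves of genus one. The forms are proportional on each of them, and each meets the outer circle in a connected set. This proves the claim.

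At least three of the five sides lie entirely in one of the two intervals or the other. Two of them lie in the same interval, and the corresponding minor tends to zero.

\emph{Step 2: the boundary of $\RR^{+}$.} Integrating $-(\theta_{1},\theta_{2})$ along the outer circle gives a periodic analytic graph in the $(z_{1},z_{2})$-plane, defined up to translation. The columns of $c$ are the differences between successive points of this graph.

On the face where the first hole is a point, the surface is $\{0\le\im z\le H\}/\Z$, with that point at a height $\rho<H$, and with outer circle $\im z=0$. There $z_{2}=\re z$, and by reflection $\d z_{1}/\d z_{2}=G(z_{2})$, where $G$ is an elliptic function with periods $1,2\ii H$ and with two simple poles, at heights $\pm\rho$. The poles of $G$ determine $H$, $\rho$ and the translation in $z_{2}$. So this face, together with the translations, parametrizes a four-dimensional family of distinct graphs. When both holes are points we obtain a three-dimensional family of other graphs, with $H=\infty$.

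No graph belongs to both open faces. Otherwise $\d z_{2}=\tilde G(z_{1})\,\d z_{1}$ for an elliptic function $\tilde G$ with simple poles. Continue this identity to a zero of $G$, where $z_{1}$ is a branched function of $z_{2}$. The right side has a zero or a pole there, and the left side has neither.

The first family is analytic and injective. So, at a generic parameter, its four variations are linearly independent functions, and they remain independent when evaluated at four generic points. Take such points close together on a strictly convex piece of the graph whose slope is not $1$. These quadruples fill an open set. By Sard's theorem, we can choose one which is a regular value of the evaluation maps of all three families. It then lies on only countably many of the graphs. Distinct analytic graphs meet in a countable set, so we can choose a nearby fifth point of our graph which lies on none of the others.

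These five points determine a matrix $c_{0}\in U$: the four short chords have distinct slopes, and the remaining chord has slope close to $1$. This matrix has exactly one preimage in $\bd\RR^{+}$, and there the restriction of $c$ to the face is an immersion.

\emph{Step 3: the degree.} By properness, $c(\bd\RR^{+})$ meets a small ball about $c_{0}$ in an embedded hypersurface which is covered once. The mod $2$ degrees of $c$ on the two sides of this hypersurface therefore differ. A neighbourhood of a regular value on the odd side proves the first assertion.

In particular, $\d c$ is invertible at some pentagon. Add $k-5$ corners to it. The matrix of the pentagon is recovered by adding columns, and the positions of the new corners are then detected to first order, because $\theta_{1}$ does not vanish on the outer circle. This proves the second assertion.
\end{proof}

\section{Polygons with holes in a cotangent bundle}\label{sec:cotangent}

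Let $W=T^{*}L$, and let $u_{n}\in\M_{\e_{n}}$ be polygons of type $(k,b)$, with $\e_{n}\to0$. By Stokes' theorem, their energy is $O(\e_{n})$. By monotonicity, their images approach the zero section. So Theorem \ref{thm:CC} provides a subsequence converging to some $\Gamma$, all of whose components are constant.

In this section, we delete from $\Gamma$ all spheres with at most two punctures, and all discs with at most two boundary punctures and no interior ones, merging the adjacent edges. An edge may now break several times.

\subsection{Clusters}
Call an edge \emph{essential} if it is exterior or non-constant. A \emph{cluster} $\nu$ is a component of the graph which remains when the essential edges are removed. It lies over a single point $x_{\nu}\in L$. Let $S_{\nu}$ be the corresponding part of the plumbed surface $\Sigma$, with one corner for each essential half-edge. The next lemma holds for every generalized curve of type $(k,b)$ with constant components.

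\begin{lemma}\label{lemma:planar}
\begin{enumerate}
\item Each $S_{\nu}$ is a polygon of some type $(k_{\nu},b_{\nu})$ with $k_{\nu}\ge2$. Its sides have distinct labels, and its holes are holes of $\Sigma$.
\item Two essential edges with the same pair of labels have no common non-critical interior point.
\end{enumerate}
\end{lemma}
\begin{proof}
Map $\Sigma$ to $L$ by collapsing the necks onto their flow lines. Suppose that a region $D\subset\Sigma$ contains no corner of $\Sigma$, and is cut off by cross-sections of necks which all lie over one point of $L$. The integral of $\d f_{i}$ along each component of $D\cap\bd\Sigma$ labelled $i$ then vanishes. Up to sign, the sum of these integrals is the total increase of the functions $f_{j}-f_{i}$ along the flow lines in $D$. Hence all flow lines in $D$ are constant.

It follows that every component of $\Sigma\setminus S_{\nu}$ contains a corner of $\Sigma$. Draw $\Sigma$ in the plane, with its corners on the outer circle. No such component can be attached to an inner circle of $S_{\nu}$, so the inner circles are holes of $\Sigma$. If two sides of $S_{\nu}$ had the label $i$, an arc in $S_{\nu}$ joining them would, together with an arc of the boundary component $i$, enclose a component of $\Sigma\setminus S_{\nu}$ but no corner. The two labels of an essential edge differ, so $k_{\nu}\ge2$. This proves (i).

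For (ii), cut both necks over the common point. The two cuts, and an arc on each of the two boundary components involved, enclose a region $D$ as above. It contains a non-constant piece of a flow line, a contradiction.
\end{proof}

\subsection{The period condition on a degenerating cluster}

\begin{lemma}\label{lemma:gradient}
We have $\sup\abs{\d u_{n}}\le C\e_{n}$.
\end{lemma}
\begin{proof}
Put $M_{n}=\sup\abs{\d u_{n}}$. The mean value inequality \cite[\S4.3]{MS} gives $M_{n}\to0$. Suppose that $M_{n}/\e_{n}\to\infty$. Recentre at points where $\abs{\d u_{n}}\ge M_{n}/2$, and magnify a standard chart by $1/M_{n}$. We obtain a non-constant holomorphic map to $\C^{d}$, with bounded derivative and real boundary values, defined on a component of $\Gamma$, a strip, or a cylinder. It grows at most linearly in $s$, so its singularities are removable. It is therefore constant, a contradiction.
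\end{proof}

Let $S_{\nu,n}\in\RR_{k_{\nu},b_{\nu}}$ be obtained from the domain of $u_{n}$ by cutting the essential necks and extending them to infinite strips. Pass to a subsequence along which $c(S_{\nu,n})$ converges to some $c^{\nu}$.

\begin{prop}\label{prop:cluster}
Equation \eqref{eq:balance} holds with $x=x_{\nu}$ and $c=c^{\nu}$.
\end{prop}
\begin{proof}
Let $S^{R}$ be $S_{\nu,n}$, truncated at distance $R$ along its ends. For fixed $R$, the map $u_{n}$ tends to $x_{\nu}$ uniformly on $S^{R}$. In a standard chart, write $u_{n}=X+\ii Y$. Then
\[
\d Y=*\d X+o(1)\abs{\d u_{n}},
\]
and $Y=\e_{n}(\nabla f_{i}(x_{\nu})+o(1))$ on the side or hole labelled $i$.

We claim that $\int_{S^{R}}\abs{\theta_{\alpha}}\abs{\d u_{n}}\le C\e_{n}$. On thick parts and strips this follows from Lemmas \ref{lemma:theta} and \ref{lemma:gradient}. On a cylinder, $\theta_{\alpha}$ is bounded, and Lemma \ref{lemma:neck} gives $\norm{\d u_{n}}_{1}\le o(1)\norm{\d u_{n}}_{1}+C\e_{n}$. This proves the claim. By Stokes' theorem,
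\[
\int_{\bd S^{R}}Y\theta_{\alpha}=\int_{S^{R}}\d Y\wedge*\d h_{\alpha}=\int_{S^{R}}\d X\wedge\d h_{\alpha}+o(\e_{n})=\int_{\bd S^{R}}X\,\d h_{\alpha}+o(\e_{n}).
\]
The form $\d h_{\alpha}$ vanishes along the sides and holes. On an end, $h_{\alpha}$ vanishes on both sides and has bounded derivative, so $\abs{\d h_{\alpha}}\le Ce^{-\pi s}$. On a cut $\{s=R\}$, we may subtract a constant from $X$, and then $X$ and $Y$ are $O(\e_{n})$. So the cuts contribute $O(\e_{n}e^{-\pi R})$.

Divide by $\e_{n}$ and let $n\to\infty$. Since $\theta_{\alpha}$ has bounded mass on the boundary, we obtain
\[
\Big|\nabla f_{\alpha}(x_{\nu})-\sum_{i}c^{\nu}_{\alpha i}\nabla f_{i}(x_{\nu})\Big|\le Ce^{-\pi R}.
\]
Now let $R\to\infty$.
\end{proof}

\subsection{Transversality}
Call a cluster \emph{smooth} if it is a single vertex with no internal edge, and in that case put $M_{\nu}=\RR_{k_{\nu},b_{\nu}}$. If the cluster is not smooth, then $S_{\nu,n}$ diverges. In that case, let $M_{\nu}$ be one of the manifolds of Lemma \ref{lemma:limitset} containing $c^{\nu}$. In both cases, $M_{\nu}$ maps smoothly to the space of matrices $c$.

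The curve $\Gamma$ now gives a solution of a finite-dimensional system. Its unknowns are the points $x_{\nu}$, a point of each $M_{\nu}$, and the finite lengths of essential edges. Its equations are:
\begin{enumerate}[label=(E\arabic*)]
\item equation \eqref{eq:balance} at each cluster;
\item $x_{\nu'}=\varphi^{\ell_{e}}(x_{\nu})$ for each essential edge of finite length;
\item $x_{\nu}\in W^{s}(q)$ for each essential half-edge of infinite length, where $q$ is the first critical point it reaches.
\end{enumerate}
A gradient graph gives a solution of the same kind, with all clusters smooth. Only countably many systems occur.

\begin{prop}\label{prop:transverse}
Let $d\ge2$. For generic $(f_{i})$, these systems are transverse at all solutions which come from limits or from gradient graphs.
\end{prop}
\begin{proof}
Generically, the differences $f_{j}-f_{i}$ are Morse--Smale, and different pairs $\{i,j\}$ have disjoint critical sets. Also, flow lines belonging to different pairs share no arc. Indeed, away from critical points, tangency of the two gradient fields to order $d+1$ along a flow line has codimension greater than $d$ in the space of jets. Assume these properties. By the Sard--Smale theorem, it suffices to show that the linearized system is onto when the functions may also vary. We treat the equations in three groups, each time using variations which do not affect the earlier groups.

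First consider the equations (E3) with $x_{\nu}=q$. At a given cluster, they all involve the same pair of labels. By Lemma \ref{lemma:planar}(i), there is at most one of them, or else there are two, involving the stable and the unstable manifold of $q$. In both cases, varying $x_{\nu}$ suffices.

Each remaining equation (E2) or (E3) belongs to a non-constant flow line. By Lemma \ref{lemma:planar}(ii) and our assumptions, this line has a non-critical point which lies on no other edge and is not one of the $x_{\nu}$. (For trees, compare \cite[\S2]{BZ}.) Perturb one of its two functions near that point, by a function which vanishes along the line and has prescribed normal derivative. This displaces the line in any transverse direction. The direction of the flow is supplied by $\ell_{e}$ in (E2), and is tangent to $W^{s}(q)$ in (E3).

Finally, by Lemma \ref{lemma:planar}(i), the function $f_{\alpha}$ of a hole of $S_{\nu}$ appears only in its own equation (E1). So we may vary $\d f_{\alpha}(x_{\nu})$.
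\end{proof}

\subsection{Conclusion of the correspondence}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Suppose that there are $V$ clusters and $E$ essential interior edges. Then
\[
\textstyle\sum k_{\nu}=2E+k\qquad\text{and}\qquad b=E-V+1+\sum b_{\nu}.
\]
If all clusters are smooth and no essential edge is broken, the expected dimension of the system is
\[
dV+\textstyle\sum(k_{\nu}+3b_{\nu}-3)+E-d\sum b_{\nu}-dE-\sum\codim W^{s}(q_{i}),
\]
which equals \eqref{eq:vdim}, and so is zero.

Every other case has negative expected dimension. A cluster which is not smooth lowers the count, by Lemma \ref{lemma:limitset}. A broken interior edge has no length parameter, and imposes at least $d$ conditions by the Morse--Smale property. A broken exterior edge replaces $W^{s}(q_{i})$ by a stable manifold of smaller dimension.

By Proposition \ref{prop:transverse}, every limit is therefore a gradient graph, and every gradient graph is rigid. Every rigid curve is a limit, by Theorem \ref{thm:gluing}, so the rigid curves are exactly the gradient graphs. Corollary \ref{cor:bijection} gives finiteness and the bijection.

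At a vertex of a rigid graph, no variation of $\Sigma_{v}$ alone preserves \eqref{eq:balance} to first order. Hence
\[
k_{v}+3b_{v}-3\le b_{v}\min(k_{v}-1,d).
\]
If $b_{v}=0$, the vertex is a triangle. Otherwise $(k_{v}-4)(b_{v}-1)\ge1$ and $(d-3)b_{v}\ge k_{v}-3$, which is \eqref{eq:exceptional}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
The flow at the $i$th corner is the gradient flow of $F_{i}=f_{i+1}-f_{i}$, with indices modulo $k=d+1$. The functions $F_{1},\dots,F_{d}$ may be chosen freely. On a ball in $\R^{d}$, with $\varsigma$ a cyclic permutation of $\{1,2,3,4\}$, put
\[
F_{i}=-\tfrac12\abs{Q-e_{i}}^{2}+Q_{\varsigma(i)}^{2}\quad(i\le4),\qquad F_{i}=-\tfrac12\abs{Q-e_{i}}^{2}\quad(4<i\le d).
\]
The stable manifolds of the critical points $e_{i}$ are four coordinate hyperplanes and $d-4$ open sets. They meet transversely at the origin, where the $\d F_{i}$ form a basis.

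Transplant this picture to a ball in $L$ so small that the rescaled metric is nearly flat. Extend the functions, and perturb them generically. Proposition \ref{prop:transverse}, applied to a single vertex without holes, shows that the stable manifolds of $F_{1},\dots,F_{k}$ are jointly transverse. So a general point $x$ of our intersection near the origin lies in an open stable manifold of $F_{k}$. We obtain corners with $\sum\codim W^{s}(q_{i})=4$, and \eqref{eq:vdim} vanishes for $b=2$. The intersection $I=\bigcap W^{s}(q_{i})$ has dimension $d-4$, and $\d f_{1}(x),\dots,\d f_{k}(x)$ are affinely independent.

By Proposition \ref{prop:odd}, choose $\Sigma\in\RR_{k,2}$ at which $c$ is an immersion. Choose the functions of the two holes so that \eqref{eq:balance} holds at $(x,\Sigma)$. By affine independence, the linearization of \eqref{eq:balance} maps the variations of $\Sigma$ injectively onto a subspace $A\subset\R^{2d}$ of codimension $d-4$. It maps $\xi\in T_{x}I$ to $(H_{1}\xi,H_{2}\xi)$, where $H_{\alpha}$ is the Hessian of $f_{\alpha}-\sum c_{\alpha i}f_{i}$ and may be any symmetric matrix. For a fixed $\xi\ne0$, the condition $(H_{1}\xi,H_{2}\xi)\in A$ has codimension $d-4$, whereas the lines in $T_{x}I$ form a space of dimension $d-5$. So the linearization is invertible for generic $H_{1},H_{2}$.

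We have found a rigid gradient graph whose only vertex has type $(k,2)$. It persists under small perturbations of the functions, and Theorem \ref{thm:planar} gives the first assertion.

Let $d=4$. By \eqref{eq:exceptional} and Lemma \ref{lemma:planar}, a gradient graph of type $(5,2)$ which is not trivalent consists of a single vertex, lying over a point of $I$. The set $I$ is finite and varies continuously under small perturbations, since intersections of stable manifolds of greater total codimension are empty. At $x$, choose the barycentric coordinates of $(\d f_{6},\d f_{7})$ in the open set of Proposition \ref{prop:odd}. At the other points of $I$, choose $\d f_{6}$ outside the convex hull of $\d f_{1},\dots,\d f_{5}$. These conditions are open, and under them the number of gradient graphs which are not trivalent is odd.
\end{proof}

\end{document}
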